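# Resonant rigidity of Euclidean space in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected Riemannian manifold that agrees with $\mathbb R^n$ outside a compact set is either isometric to $\mathbb R^n$ or has infinitely many scattering resonances. For general metrics this was known only in dimensions at most six. In odd dimensions we prove it through an exact sum rule, which identifies $\sum\lambda_j^{-n-2}$ with an energy that vanishes only for Euclidean space. In even dimensions we show that the number of resonances of modulus at most $r$ on the first non-physical sheet is not $o(r^{n-1})$.

## 1. Introduction

Throughout, $(M,g)$ is a smooth connected Riemannian manifold without boundary, of dimension $n\ge2$, which is *Euclidean at infinity*. This means that it is obtained from $\mathbb R^n$ by replacing a ball with a compact piece of arbitrary topology and metric. After scaling, we assume that the ball is the unit ball.

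Let $\Delta=\operatorname{div}\nabla$ and $P=-\Delta$. The resolvent $R(\lambda)=(P-\lambda^2)^{-1}$, defined for $\operatorname{Im}\lambda>0$, continues meromorphically as a map $L^2_{\rm comp}\to L^2_{\rm loc}$. The continuation is to $\mathbb C$ for odd $n$ and to the logarithmic cover of $\mathbb C\setminus\{0\}$ for even $n$. Its poles are the *resonances*. Let $\lambda_j$ be those with $-\pi<\arg\lambda_j<0$, repeated with multiplicity, and put
$$N(r)=\#\{j:|\lambda_j|\le r\}.$$
For odd $n$ these are all the resonances. For $\mathbb R^n$ we have $N\equiv0$. The problem we settle is whether every other $(M,g)$ has resonances.

### Previous results

Sá Barreto and Tang [ST] in odd dimensions, and Tang [T] in even dimensions, approached this problem through heat invariants. Their method gives infinitely many resonances for non-flat perturbations of $\mathbb R^n$ when $3\le n\le6$. It rests on the invariant
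$$\int_M\Big(2|\mathrm{Weyl}|^2+\frac{2(6-n)}{n-2}|\mathrm{Ric}_0|^2+c_n\,\mathrm{Scal}^2\Big),\qquad c_n>0,$$
where $\mathrm{Ric}_0$ is the traceless Ricci tensor. For $n\ge7$ the integrand is indefinite, and the method needs an additional hypothesis such as closeness to the Euclidean metric. The same barrier limits Tanno's spectral characterization of round spheres; see [DH].

For even $n$, Christiansen [C17] proved the sharp bound $N(r)\asymp r^n$, provided the compact piece and the ball it replaces have different volumes. Other lower bounds assume trapping; see the references in [C17]. To my knowledge, even the existence of one resonance for a general non-flat metric was open for every $n\ge7$.

### New results

**Theorem 1.** *Suppose $(M,g)$ is Euclidean at infinity and not isometric to $\mathbb R^n$. Then it has infinitely many resonances. More precisely,*
$$\limsup_{r\to\infty}\frac{N(r)}{r}>0\quad(n\ge3\text{ odd}),\qquad\quad \limsup_{r\to\infty}\frac{N(r)}{r^{n-1}}>0\quad(n\ge2\text{ even}).$$

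There is no assumption on curvature, volume, topology or trapping. In particular, $\mathbb R^n$ is determined by its resonances in this class. It is also determined by its scattering phase, since the phase determines the $\lambda_j$. General metrics are not so determined [GP].

For odd $n$ and $\omega\in S^{n-1}$, let $u_\omega$ and $v_\omega$ be the functions on $M$ with
$$\Delta u_\omega=0,\qquad \Delta v_\omega=1-|\nabla u_\omega|^2,\qquad u_\omega-x\cdot\omega\to0\ \text{ and }\ v_\omega\to0\ \text{ at infinity}.\tag{1}$$
They are unique and real by the maximum principle. Their existence is shown in §3. Define
$$\mathcal E(g)=\int_{S^{n-1}}\int_M|\nabla v_\omega|^2\,d\mathrm{vol}\,d\omega .$$

**Theorem 2.** *For odd $n\ge3$,*
$$\sum_j\lambda_j^{-n-2}=\frac{i\pi(n+2)}{2(2\pi)^n}\,\mathcal E(g).$$
*Moreover, $\mathcal E(g)=0$ if and only if $(M,g)$ is isometric to $\mathbb R^n$.*

The bounds in Theorem 1 are not claimed to be optimal; the general upper bound is $O(r^n)$.

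### Origin of the method

The starting point is Christiansen's proof that Neumann resonances determine a ball [C08]. She uses the fact that constants solve the zero-energy problem to show that the scattering matrix equals the identity to high order at $\lambda=0$. She then compares this with the Hadamard factorization of its determinant, which leaves only the coefficient of $\lambda^n$ undetermined.

We carry this comparison two orders past that coefficient. The coefficient of $\lambda^{n+2}$ depends only on the resonances, and it has a definite sign in every odd dimension. This sign is a scattering analogue of the negativity of the Burnett tensor in periodic homogenization, due to Conca, Orive and Vanninathan [COV].

The step from one resonance to a linear lower bound is modelled on Sá Barreto's result for potentials [SB]. In even dimensions we use a different positive quantity, the logarithm of the modulus of the determinant on the negative axis. Its non-negativity was observed in [C17]. We bound it from below using Gromov's boundary rigidity theorem.

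## 2. Known facts

Let $P_0$ be the non-negative Laplacian of $\mathbb R^n$ and $R_0$ its resolvent. Fix $\chi\in C^\infty$ supported in $\{|x|\ge2\}$ and equal to $1$ on $\{|x|\ge3\}$. We regard it as a function on both $M$ and $\mathbb R^n$. The operator $P$ is a black box operator in the sense of [SZ], and we use the following results about such operators.

**(A) Resolvent** ([SZ], [V], [DZ, Ch. 4]). There are no nonzero poles with $0\le\arg\lambda\le\pi$, and $N(r)=O(r^n)$. For odd $n$ the resonances are invariant under $\lambda\mapsto-\bar\lambda$.

**(B) Scattering matrix** ([DZ, §4.4], [CH]). The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itP}\chi e^{-itP_0}$ exist, and $\mathbf S=W_+^*W_-$ is unitary. On the Fourier side, $\mathbf S$ acts on each sphere $|\xi|=\lambda$ by a unitary operator $S(\lambda)=I+A(\lambda)$ on $L^2(S^{n-1})$. Put
$$\psi=\chi e^{i\lambda x\cdot\omega}-R(\lambda)[P,\chi]e^{i\lambda x\cdot\omega}.$$
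Then $A(\lambda)$ has kernel $-i\pi(2\pi)^{-n}\lambda^{n-2}T(\lambda;\theta,\omega)$, where for any $r>3$
$$T(\lambda;\theta,\omega)=\int_{|x|=r}\big(e^{-i\lambda x\cdot\theta}\partial_r\psi-\psi\,\partial_re^{-i\lambda x\cdot\theta}\big)\,dS.\tag{2}$$

The function $s=\det S$ continues meromorphically, with no nonzero poles in $0\le\arg\lambda\le\pi$. Its zeros in $0<\arg\lambda<\pi$ are the $\bar\lambda_j$, with multiplicity. By [CH, Prop. 2.1],
$$s(\lambda)s(-\lambda)=1\quad(n\text{ odd}),\qquad s(e^{i\pi}t)=\det\big(2I-S(t)^*\big)\quad(n\text{ even},\ t>0).\tag{3}$$

**(C) Heat expansion** ([C98], [Z1], [Z2]). For $\lambda>0$ put $\sigma'(\lambda)=s'(\lambda)/(2\pi i\,s(\lambda))$, which is real. The Birman–Krein formula and the local heat expansion give constants $\beta,a_k$ such that
$$\int_0^\infty e^{-\tau\lambda^2}\sigma'(\lambda)\,d\lambda\sim\beta+\sum_{k\ge0}a_k\tau^{k-n/2},\qquad\tau\downarrow0.\tag{4}$$
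We use only the form of this expansion.

**(D) Factorization.** Let $E_p(x)=(1-x)\exp\sum_{k=1}^px^k/k$. For odd $n$ there is a polynomial $q$ such that [Z1]
$$s(\lambda)=e^{iq(\lambda)}\prod_j\frac{E_n(-\lambda/\lambda_j)}{E_n(\lambda/\lambda_j)}.\tag{5}$$

For even $n$, in the region $|\lambda|>1$, $-\pi/3<\arg\lambda<4\pi/3$, one has $s=e^{q}\,\Pi_1/\Pi_2$. Here $q$ is holomorphic and polynomially bounded, and $\Pi_1,\Pi_2$ are canonical products of finite genus. See [Z2, §2] and [C17, proof of Lemma 3.3]. The latter treats the conjugate sector, and the identity $s(\lambda)\overline{s(\bar\lambda)}=1$ transfers the result.

We also need one geometric theorem.

**(E) Boundary rigidity** ([G, §5.5]; see also [BI]). A compact connected Riemannian manifold with the same boundary and the same boundary distance function as a Euclidean ball is isometric to that ball, by an isometry fixing the boundary.

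### Two consequences

Let $\Pi=\prod_jE_p(\lambda/b_j)$, where $\#\{|b_j|\le r\}=O(r^p)$. The logarithmic derivative of one factor is
$$\frac{(\lambda/b)^p}{\lambda-b}=\frac1{\lambda-b}+\sum_{k=1}^p\lambda^{k-1}b^{-k}.$$
The $L^1(0,r)$ norm of its imaginary part is at most $\pi+C(r/|b|)^p$ if $|b|\le2r$, and at most $C(r/|b|)^{p+1}$ otherwise. Summing gives
$$\int_0^r|\operatorname{Im}(\Pi'/\Pi)|\,d\lambda=O(r^p\log r).\tag{6}$$
Thus $\int_2^r|\sigma'|$ is polynomially bounded in both parities.

For odd $n$, **the polynomial $q$ in (5) has degree at most $n$, and $q'$ is even**. Indeed, both $s$ and the product in (5) have modulus one on $\mathbb R$, so $q$ is real. By (6), the product contributes $O(\tau^{-n/2}\log(1/\tau))$ to the left side of (4). A polynomial $q$ of degree $d>n$ would contribute a leading term $c\tau^{-d/2}$ with $c\ne0$, contradicting (4). Evenness of $q'$ follows from (3).

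## 3. The sum rule

In this section $n\ge3$ is odd. Put $z=i\lambda$ and $r=|x|$. The free resolvent is entire, with kernel
$$R_0(\lambda;x,x')=\sum_{k\ge0}c_kz^k|x-x'|^{2-n+k}.\tag{7}$$

**Step 1: $R(\lambda)$ is holomorphic at $0$.** For compactly supported $f$,
$$\chi R(\lambda)f=R_0(\lambda)\big(\chi f+[P,\chi]R(\lambda)f\big).$$
This holds for $\operatorname{Im}\lambda>0$, and hence everywhere by continuation. Suppose $R(\lambda)f$ had a pole at $0$ with leading coefficient $u\neq0$. Then $\Delta u=0$, and $\chi u=R_0(0)[P,\chi]u$ tends to zero at infinity. This contradicts the maximum principle.

**Step 2: the expansion at infinity.** Fix $\omega$ and write $\ell=x\cdot\omega$. By Step 1 and elliptic regularity, $\psi=\sum_{j\ge0}z^j\psi_j$ is holomorphic near $z=0$ with values in $C^\infty(M)$, and is smooth in $\omega$. It solves $\Delta\psi=z^2\psi$. As in Step 1,
$$\chi(\psi-e^{z\ell})=R_0(\lambda)f,\qquad f=[P_0,\chi](\psi-e^{z\ell})=\sum_{j\ge0}z^jf_j,\tag{8}$$
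and all the $f_j$ are supported in $\{|x|\le3\}$.

The function $\psi_0$ is harmonic and tends to $1$ at infinity. Hence $\psi_0\equiv1$ and $f_0=0$.

Next, $\psi_1$ is harmonic on $M$ and $\ell$ is harmonic on $\mathbb R^n$, so both have zero flux through large spheres. Since $f_1=P_0\big(\chi(\psi_1-\ell)\big)$, it follows that $\int f_1=0$.

Applying Green's formula to (2), we get
$$T(\lambda;\theta,\omega)=-\int e^{-zx\cdot\theta}f\,dx=O(z^2),$$
with all derivatives in $\theta$ and $\omega$. Therefore $A(\lambda)=O(\lambda^n)$ in trace norm, and
$$\log s(\lambda)=-i\pi(2\pi)^{-n}\lambda^{n-2}\int_{S^{n-1}}T(\lambda;\omega,\omega)\,d\omega+O(\lambda^{2n}).\tag{9}$$

Write $\mathcal O(r^a)$ for a function that is $O(r^a)$ at infinity and has gradient $O(r^{a-1})$. By (7) and (8), for large $r$ the coefficient of $z^j$ in $\psi-e^{z\ell}$ is
$$\sum_{m=1}^jc_{j-m}\int|x-x'|^{2-n+j-m}f_m(x')\,dx'=\mathcal O(r^{j-n}).$$
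For the term $m=1$, the estimate uses $\int f_1=0$. Multiplying by $e^{-z\ell}$ gives
$$H:=e^{-z\ell}\psi=1+\sum_{j\ge1}z^jH_j,\qquad H_j=\mathcal O(r^{j-n}).\tag{10}$$

**Step 3: taking the logarithm.** Since $\psi_0=1$, the formal power series $\log\psi=\sum_{j\ge1}z^j\phi_j$ has smooth coefficients on all of $M$. Near infinity, $\log\psi=z\ell+\log H$. By (10),
$$\phi_1=\ell+H_1,\qquad\phi_j=H_j+\mathcal O(r^{j-2n})\quad(j\ge2).\tag{11}$$

The equation $\Delta\psi=z^2\psi$ becomes
$$\Delta\log\psi+g(\nabla\log\psi,\nabla\log\psi)=z^2.$$
Its coefficients of $z$ and $z^2$ are
$$\Delta\phi_1=0,\qquad \Delta\phi_2=1-g(\nabla\phi_1,\nabla\phi_1).$$
Together with (10) and (11), these show that $u=\phi_1$ and $v=\phi_2$ solve (1). Also $v=\mathcal O(r^{2-n})$, so $v$ has finite Dirichlet energy.

The coefficient of $z^4$ is
$$\Delta\phi_4+2g(\nabla u,\nabla\phi_3)+|\nabla v|^2=0.$$
Because $u$ is harmonic, this is the divergence identity
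$$\operatorname{div}\big(\nabla\phi_4+2\phi_3\nabla u\big)=-|\nabla v|^2.\tag{12}$$

**Step 4: the fourth-order forward amplitude.** Substituting $\psi=e^{z\ell}H$ into (2) gives
$$T(\lambda;\omega,\omega)=\int_{|x|=r}\big(\partial_rH+2zH\,\partial_r\ell\big)\,dS .$$
Its coefficient of $z^4=\lambda^4$ is
$$T_4(\omega)=\int_{|x|=r}\big(\partial_rH_4+2H_3\,\partial_r\ell\big)\,dS,$$
which is independent of $r$. By (10) and (11), each of
$$\partial_r(\phi_4-H_4),\qquad(\phi_3-H_3)\,\partial_r\ell,\qquad\phi_3\,\partial_r(u-\ell)$$
is $O(r^{3-2n})$. Hence
$$T_4(\omega)=\int_{|x|=r}\big(\partial_r\phi_4+2\phi_3\,\partial_ru\big)\,dS+O(r^{2-n}).$$
Apply (12) and let $r\to\infty$ to obtain
$$T_4(\omega)=-\int_M|\nabla v_\omega|^2.\tag{13}$$

**Proof of Theorem 2.** Since $2n>n+2$, equations (9) and (13) show that the coefficient of $\lambda^{n+2}$ in $\log s$ is $i\pi(2\pi)^{-n}\mathcal E(g)$.

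On the other hand, $\log E_n(x)=-\sum_{k>n}x^k/k$, the degree of $q$ is at most $n$, and $n+2$ is odd. By (5), the same coefficient equals $\frac2{n+2}\sum_j\lambda_j^{-n-2}$. This proves the formula.

Suppose $\mathcal E(g)=0$. Then $v_\omega$ is constant for almost every $\omega$, so $|\nabla u_\omega|\equiv1$ for those $\omega$. By uniqueness in (1), $u_\omega=\sum_i\omega_iu_{e_i}$. Continuity in $\omega$ and polarization now give
$$g(\nabla u_{e_i},\nabla u_{e_k})=\delta_{ik}.$$
Thus $(u_{e_1},\dots,u_{e_n}):M\to\mathbb R^n$ is a local isometry. Since $M$ is complete and connected, it is a covering map, and hence an isometry.

Conversely, $\mathbb R^n$ has no resonances, so the formula gives $\mathcal E=0$. ∎

*A check on the constants, not used below.* The computation of (13) also applies outside the unit ball in $\mathbb R^3$ with Neumann conditions. There, with $P_2$ the Legendre polynomial,
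$$v=\frac1{6r}-\frac1{24r^4}+\frac{P_2(x\cdot\omega/r)}3\Big(-\frac1r+\frac2{3r^3}-\frac1{4r^4}\Big),\qquad\frac1{4\pi}\int|\nabla v|^2=\frac{67}{540}.$$
This should equal the coefficient of $\lambda^5$ in $\sum(2l+1)\delta_l$, where the $\delta_l$ are the classical phase shifts. That coefficient is $\frac15-\frac3{20}+\frac2{27}=\frac{67}{540}$.

## 4. Theorem 1 in odd dimensions

By Theorem 2, a non-Euclidean $M$ has at least one resonance. It therefore suffices to prove the following.

**Proposition 3.** *If $n$ is odd and $N(r)=o(r)$, then there are no resonances.*

*Proof.* Put $\mu_j=i\lambda_j$. These numbers have positive real part, are invariant under conjugation, and satisfy $\sum|\mu_j|^{-2}<\infty$. Define
$$F(z)=\sum_j\Big(\frac1{z+\mu_j}-\frac1{\mu_j}\Big).$$
Differentiating (5) shows that $\sigma'(\lambda)-\pi^{-1}\operatorname{Re}F(i\lambda)$ is an even polynomial.

**Step 1: asymptotics of $F$.** For $|\mu|\ge1$ and $\operatorname{Re}\mu>0$,
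$$\int_{\mathbb R}\Big|\operatorname{Re}\Big(\frac1{i\lambda+\mu}-\frac1\mu\Big)\Big|\frac{d\lambda}{(1+\lambda^2)^2}\le C|\mu|^{-2}.\tag{14}$$
Indeed, on $|\lambda|\le|\mu|/2$ the difference is at most $2|\lambda||\mu|^{-2}$ in modulus. On the complement, estimate the two terms separately, using $\operatorname{Re}(i\lambda+\mu)^{-1}>0$ and $\int_{\mathbb R}\operatorname{Re}(i\lambda+\mu)^{-1}d\lambda=\pi$.

It follows that
$$Z(\tau):=\frac1\pi\int_0^\infty e^{-\tau\lambda^2}\operatorname{Re}F(i\lambda)\,d\lambda=O(1+\tau^{-2}).$$
An even polynomial contributes only half-odd-integer powers of $\tau$ to (4). Since $n$ is odd, we obtain
$$Z(\tau)\sim\beta+\sum_{k\ge0}b_k\tau^{k-3/2}.\tag{15}$$

For $|\arg z|<\pi/4$,
$$\int_0^\infty\tau e^{-\tau z^2}Z(\tau)\,d\tau=\frac1\pi\int_0^\infty\frac{\operatorname{Re}F(i\lambda)}{(\lambda^2+z^2)^2}\,d\lambda=-\frac1{4z}\Big(\frac{F(z)}z\Big)'.$$
For finite conjugation-invariant sums, the last equality follows by differentiating
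$$\frac2\pi\int_0^\infty\Big(\frac{\mu}{\mu^2+\lambda^2}-\frac1\mu\Big)\frac{d\lambda}{\lambda^2+z^2}=\frac1z\Big(\frac1{z+\mu}-\frac1\mu\Big).$$
Estimate (14) permits passage to the limit.

Apply Watson's lemma to (15) and integrate in $z$. As $z\to\infty$ in $|\arg z|\le\pi/8$, this gives
$$F(z)\sim\alpha_2z^2+\alpha_1z+\frac{2\beta}z+\sum_{k\ge0}d_kz^{-2k}.\tag{16}$$

**Step 2: there are finitely many resonances.** For real $r\to\infty$,
$$\Big|F(r)+\sum_{|\mu_j|\le r}\mu_j^{-1}\Big|\le\frac{N(r)}r+r\sum_{|\mu_j|>r}|\mu_j|^{-2}=o(1).$$
Thus $F(r)=O(\log r)$, so $\alpha_1=\alpha_2=0$. Consequently $\sum_{|\mu_j|\le r}\mu_j^{-1}\to-d_0$. Hence
$$\Psi(z)=\lim_{r\to\infty}\prod_{|\mu_j|\le r}(1+z/\mu_j)$$
is entire, with $\Psi'/\Psi=F-d_0$. It has exponential type zero, because for $|z|=r$
$$\log|\Psi(z)|\le\sum_{|\mu_j|\le2r}\log\Big(1+\frac r{|\mu_j|}\Big)+r\Big|\sum_{|\mu_j|>2r}\mu_j^{-1}\Big|+Cr^2\sum_{|\mu_j|>2r}|\mu_j|^{-2}=o(r).$$

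By (16), $\Psi'/\Psi=O(1/|z|)$ in the sector $|\arg z|\le\pi/8$, so $\Psi$ is polynomially bounded there. Since $\operatorname{Re}\mu_j>0$, comparing factors gives
$$|\Psi(iy)|\le|\Psi(3|y|+iy)|\qquad(y\in\mathbb R).$$
The point $3|y|+iy$ lies in the sector, so $\Psi$ is polynomially bounded on the imaginary axis. The Phragmén–Lindelöf principle, applied in the left and right half-planes, shows that $\Psi$ is a polynomial.

**Step 3: there are none.** We now have the finite sum $F(z)-d_0=\sum_j(z+\mu_j)^{-1}$. Expansion (16) contains no term $z^{-2k-1}$ with $k\ge1$. Hence $\sum_j\mu_j^{2k}=0$ for every $k\ge1$. By Newton's identities, this is impossible for a nonempty finite family of nonzero numbers $\mu_j^2$. ∎

## 5. Theorem 1 in even dimensions

### A lower bound for the scattering matrix

**Proposition 4.** *If $M$ is not isometric to $\mathbb R^n$, there is $c>0$ such that, for all large $r$,*
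$$\int_r^{4r}\|A(\lambda)\|_{\rm HS}^2\,d\lambda\ge c\,r^n.$$

*Proof.* **Step 1: some geodesic is affected.** Suppose $|x_0|=4$, $|\xi_0|=1$ and $x_0\cdot\xi_0<0$. Let $L=-2x_0\cdot\xi_0$ be the length of the corresponding Euclidean chord. We claim that for some such pair
$$\exp_{x_0}(L\xi_0)\ne x_0+L\xi_0.\tag{17}$$

A geodesic on the sphere $|x|=4$ with tangential or outward velocity never returns to that sphere. So a geodesic starting on the sphere meets it again at most once. If it does, it starts strictly inward and stays inside until that meeting.

Suppose (17) always fails. Then a minimizing geodesic from $x_0$ to another point $x_1$ of the sphere must have $x_1=x_0+L\xi_0$ and length $L=|x_1-x_0|$. By (E), $M\setminus\{|x|>4\}$ is a Euclidean ball, and so $M$ is isometric to $\mathbb R^n$. This proves the claim.

Fix such $x_0,\xi_0,L$. Choose a small neighbourhood $\Omega$ of $(x_0,\xi_0)$ in $\mathbb R^{2n}$ and $c_0>0$ so that every $(y,\eta)\in\Omega$ satisfies:

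- $|y|<5$ and $3/4<|\eta|<3/2$;
- $\exp_y(L\eta)\ne y+L\eta$;
- $|y+t\eta|\ge3+c_0(1+|t|)$ whenever $t\le0$ or $t\ge L$.

**Step 2: wave packets.** Take $a\in C_c^\infty(\{|k|<1\})$ with $\|a\|_2=1$. For small $h>0$ define unit vectors $\varphi=\varphi_{y,\eta}$ by their unitary Fourier transforms
$$\hat\varphi(\xi)=h^{n/4}a\big(h^{1/2}(\xi-\eta/h)\big)e^{-iy\cdot\xi}.$$
We show that, for each $(y,\eta)\in\Omega$,
$$\langle\mathbf S\varphi,\varphi\rangle\to0\qquad(h\to0).\tag{18}$$

Let $U(t)=e^{-ithP/2}$ and $U_0(t)=e^{-ithP_0/2}$. Direct calculation gives
$$U_0(t)\varphi(x)=e^{i((x-y)\cdot\eta-t|\eta|^2/2)/h}\,h^{-n/4}\,b\Big(t,\frac{x-y-t\eta}{\sqrt h}\Big),$$
where
$$b(t,X)=(2\pi)^{-n/2}\int e^{iX\cdot k-it|k|^2/2}a(k)\,dk.$$
By non-stationary phase, $b$ and its $X$-derivatives are $O(|X|^{-m})$ for every $m$, uniformly in $|X|\ge2|t|+1$. The commutator $[P_0,\chi]$ is supported in $\{|x|\le3\}$. So for $t\le0$ or $t\ge L$, and for every $m$,
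$$\|[P_0,\chi]U_0(t)\varphi\|=O\big(h^m(1+|t|)^{-m}\big).$$

Integrating the derivative of $U(-t)\chi U_0(t)\varphi$ over these two half-lines yields
$$W_-\varphi=\chi\varphi+o(1),\qquad W_+\varphi=U(-L)\chi U_0(L)\varphi+o(1).$$
Therefore
$$\langle\mathbf S\varphi,\varphi\rangle=\langle U(L)\chi\varphi,\ \chi U_0(L)\varphi\rangle+o(1).$$

The family $\chi\varphi$ has semiclassical measure $\delta_{(y,\eta)}$. By Egorov's theorem [Z3], the $L^2$ mass of $U(L)\chi\varphi$ concentrates at $\exp_y(L\eta)$. The mass of $\chi U_0(L)\varphi$ concentrates at the different point $y+L\eta$. This proves (18).

Since $\mathbf S$ is unitary, dominated convergence now gives
$$\int_\Omega\|(\mathbf S-I)\varphi_{y,\eta}\|^2\,dy\,d\eta\to2|\Omega|.\tag{19}$$

**Step 3: comparison with the Hilbert–Schmidt norm.** The Agmon–Hörmander estimate [H, Thm. 7.1.26] gives, after rescaling,
$$\lambda^{n-1}\int_{|y|<5}\Big|\int_{S^{n-1}}e^{-i\lambda y\cdot\omega}G(\omega)\,d\omega\Big|^2dy\le C\|G\|_2^2.$$
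Apply it to $G(\omega)=h^{n/4}a\big(h^{1/2}(\lambda\omega-\eta/h)\big)\overline{e(\omega)}$, with $e\in L^2(S^{n-1})$, and integrate in $\eta$. The result is
$$\lambda^{n-1}\int_\Omega|\langle\hat\varphi_{y,\eta}(\lambda\,\cdot),e\rangle|^2\,dy\,d\eta\le Ch^n\|e\|_2^2.$$

Take $e=A(\lambda)^*e_k$, sum over an orthonormal basis $(e_k)$, and integrate in $\lambda$. For small $h$, $\hat\varphi$ is supported in $1/(2h)\le|\xi|\le2/h$. Hence
$$\int_\Omega\|(\mathbf S-I)\varphi_{y,\eta}\|^2\,dy\,d\eta\le Ch^n\int_{1/(2h)}^{2/h}\|A(\lambda)\|_{\rm HS}^2\,d\lambda.$$
Combine this with (19) and set $r=1/(2h)$. ∎

### From scattering to resonances

Let $n$ be even and $M$ not isometric to $\mathbb R^n$. Put $w(t)=\log|s(e^{i\pi}t)|$ for $t>0$, and let $\nu_k$ be the eigenvalues of $S(t)$. For $|\nu|=1$ we have $|2-\bar\nu|^2=1+2|\nu-1|^2$. Also $\frac12\log(1+2x)\ge x/4$ on $[0,4]$. So (3) gives
$$w(t)=\frac12\sum_k\log\big(1+2|\nu_k-1|^2\big)\ge\frac14\|A(t)\|_{\rm HS}^2\ge0.\tag{20}$$

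Write $\bar\lambda_j=|\lambda_j|e^{i\theta_j}$ with $0<\theta_j<\pi$. Fix $r_0\ge2$ different from every $|\lambda_j|$. For large $\operatorname{Re}z$ define
$$\mathcal M(z)=\int_{r_0}^\infty\lambda^{-z}\sigma'(\lambda)\,d\lambda=\frac1{\Gamma(z/2)}\int_0^\infty\tau^{z/2-1}\int_{r_0}^\infty e^{-\tau\lambda^2}\sigma'(\lambda)\,d\lambda\,d\tau.$$
The inner integral decays exponentially as $\tau\to\infty$. It differs from the left side of (4) by an entire function of $\tau$. Thus $\mathcal M$ continues meromorphically with at most simple poles, all at integers. In particular, **$\sin(\pi z)\mathcal M(z)$ is entire**.

The logarithmic derivative of a canonical product of finite genus is polynomially bounded on circles whose radii avoid a set of finite measure. By (D) and Cauchy's estimates, there are therefore $m$ and radii $r_k\to\infty$ such that
$$|s'/s|\le r_k^m\quad\text{on }\ |\lambda|=r_k,\ \ 0\le\arg\lambda\le\pi.$$
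Since $|s(r_k)|=1$, this also gives $w(r_k)\le\pi r_k^{m+1}$.

For large real $z$, integrate $e^{i\pi z}\lambda^{-z}s'(\lambda)/s(\lambda)$ around the upper half-annulus $r_0<|\lambda|<r_k$. Take real parts and let $k\to\infty$. The contributions are as follows.

- The outer arc contributes $0$ in the limit.
- The inner arc contributes the restriction of an entire function of $z$.
- The positive axis contributes $-2\pi\sin(\pi z)\mathcal M(z)$.
- The negative axis contributes the limit of $-\int_{r_0}^{r_k}t^{-z}w'(t)\,dt$.
- The residues sum to $-2\pi\sum_{|\lambda_j|>r_0}|\lambda_j|^{-z}\sin\big(z(\pi-\theta_j)\big)$.

After integrating by parts on the negative axis, we obtain
$$z\int_{r_0}^\infty w(t)\,t^{-z-1}\,dt=2\pi\sum_{|\lambda_j|>r_0}|\lambda_j|^{-z}\sin\big(z(\pi-\theta_j)\big)+K(z),\tag{21}$$
with $K$ entire. In particular, the integral converges for large $z$.

Suppose now that $N(r)=o(r^{n-1})$. Then the right side of (21) is holomorphic in $\operatorname{Re}z>n-1$. By Landau's theorem, the Mellin integral of a non-negative function is singular at its abscissa of convergence. Hence the left side converges, and (21) holds, throughout this half-plane.

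Set $z=n-1+\varepsilon$ and let $\varepsilon\downarrow0$. The right side of (21) is at most
$$2\pi z\int_{r_0}^\infty N(t)\,t^{-n-\varepsilon}\,dt+O(1)=o(1/\varepsilon).$$
By (20) and Proposition 4, applied on the intervals $[4^k,4^{k+1}]$, the left side is at least
$$c\sum_{k\ge k_0}4^{kn}\,4^{-(k+1)(n+\varepsilon)}\ge c'/\varepsilon$$
for constants $c,c'>0$. This contradiction completes the proof of Theorem 1. ∎
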